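\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}[theorem]{Sublemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\BB{\mathcal{B}}
\def\FF{\mathcal{F}}
\def\LL{\mathcal{L}}
\def\MM{\mathcal{M}}
\def\UU{\mathcal{U}}
\def\NN{\mathbf{N}}
\def\supp{\operatorname{supp}}
\def\dist{\operatorname{dist}}
\def\ress{\rho_{ess}}

\begin{document}
\title{Sharp essential spectral radii for Anosov transfer operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the essential spectral radius of the weighted transfer operator of a $C^r$ Anosov diffeomorphism on Baladi's spaces $\UU^{t,s}_p$, in all dimensions, for $1\le p<\infty$ and $-(r-1)<s<-t<0$. For $p=1$ it is equal to the upper bound of Baladi and Tsujii. On surfaces, for nowhere vanishing weights, no space of the same regularity does better. This fails in dimension three. Finally, on surfaces, for generic weights and for the Perron--Frobenius operator of a generic map, no Banach space of distributions containing $C^\infty$ improves on the scale $\UU^{t,s}_1$. For generic weights, Kitaev's radius is the exact radius of convergence of the dynamical determinant.
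\end{abstract}
\maketitle

\section{Introduction}

This note has two aims: to compute exactly the essential spectral radius of transfer operators on the anisotropic spaces $\UU^{t,s}_p$ of Baladi \cite{Ba1}, and to decide whether another space could do better.

Throughout, $T$ is a transitive $C^r$ Anosov diffeomorphism of a compact connected Riemannian manifold $M$ of dimension $d=d_s+d_u$, with $1<r<\infty$. We put $\alpha=r-1$. A complex weight $g\in C^\alpha(M)$ defines the transfer operator
$$\LL_g\varphi=(g\varphi)\circ T^{-1}.$$
Since the work of Blank, Keller and Liverani \cite{BKL}, this operator has been studied on spaces of anisotropic distributions. Its eigenvalues describe correlations up to an error governed by the essential spectral radius $\ress$, so one wants $\ress$ to be small.

Let $J^s=|\det DT|_{E^s}|$. Write $h_\mu$ for the entropy and $\chi_\mu$ for the top Lyapunov exponent of an ergodic measure $\mu$. For $t,v\ge0$ and $1\le p<\infty$, set
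\begin{align*}
Q^u(t)&=\exp\sup_\mu\Bigl\{h_\mu+\int\log(|g|J^s)\,d\mu+t\chi_\mu(DT^{-1}|_{E^u})\Bigr\},\\
Q^s_p(v)&=\exp\sup_\mu\Bigl\{\frac1p\Bigl(h_\mu+\int\log(|g|^pJ^s)\,d\mu\Bigr)+v\chi_\mu(DT|_{E^s})\Bigr\},\\
Q^{t,v}&=\max\{Q^u(t),Q^s_1(v)\},\qquad Q_\alpha=\inf\{Q^{t,v}\mid t,v>0,\ t+v<\alpha\}.
\end{align*}
The best known upper bound is due to Baladi and Tsujii \cite[Theorem 1.1]{BT2}. For $t,v>0$ with $t+v<\alpha$, they obtain $\ress\le Q^{t,v}$ on a space $\BB$ such that
\begin{equation}\label{reg}
C^{t'}\subset\BB\subset(C^{v'})^*\qquad\text{for all }t'>t,\ v'>v,
\end{equation}
and they express the belief that this bound is optimal. Kitaev \cite{Ki} (see also \cite[Theorem 1.5]{BT2}) had shown that the dynamical determinant
$$d_g(z)=\exp\Bigl(-\sum_{n\ge1}\frac{z^n}{n}\sum_{T^nx=x}\frac{\prod_{k=0}^{n-1}g(T^kx)}{|\det(\mathrm{id}-DT^{-n}_x)|}\Bigr)$$
is holomorphic for $|z|<1/Q_\alpha$. The spaces $\UU^{t,s}_p$ were introduced with discontinuous systems in mind (see \cite{Ba2}). The main result of \cite{Ba1}, its Theorem 4.1, is the inequality $\ress\le Q^{t,|t+s|}$ for $p=1$ and $d_s=1$. In its corrected form it requires $t-\alpha<s<-t<0$. The case $d_s>1$ is sketched there in a remark.

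Our first result (Theorem~\ref{main}) is the equality
$$\ress(\LL_g|_{\UU^{t,s}_p})=\max\{Q^u(t),\,Q^s_p(|t+s|)\}$$
for all $d_s$, all $1\le p<\infty$ and all $-\alpha<s<-t<0$. Thanks to the larger range of $s$, the infimum of these radii is $Q_\alpha$.

To compare with other spaces, call a Banach space $\BB$ a \emph{space for $\LL_g$} if there are continuous inclusions $C^\infty(M)\subset\BB\subset\mathcal D'(M)$, and a bounded operator on $\BB$ whose powers agree with those of $\LL_g$ on $C^\infty(M)$. Let $\rho_*(T,g)$ be the infimum of $\ress$ over all such spaces, so that $\rho_*\le Q_\alpha$.

For nowhere vanishing $g$, Theorem~\ref{univ} gives a lower bound on every space satisfying \eqref{reg}. On surfaces this bound is $Q^{t,v}$, which confirms the belief of Baladi and Tsujii. In dimension three the same statement is false (Appendix~\ref{three}). Theorem~\ref{generic} drops \eqref{reg} altogether: on surfaces,
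$$\rho_*(T,g)=Q_\alpha$$
for every $T$ and generic $g$, and also for generic $T$ and $g=|\det DT|^{-1}$. For generic $g$, moreover, Kitaev's disc is maximal. We do not know the generic value of $\rho_*$ when $d\ge3$, and we do not treat discontinuous maps.

Section~\ref{tour} reviews earlier lower bounds and the tools that we quote. Section~\ref{spaces} recalls the spaces. Theorems~\ref{main}, \ref{univ} and \ref{generic} are proved in Sections~\ref{compute}, \ref{prescribed} and \ref{all}. Appendix~\ref{three} contains the counterexample, and Appendix~\ref{nsp} a non-stationary phase lemma.

\section{A short review of lower bounds and tools}\label{tour}

{\bf Lower bounds.} For expanding maps, the essential spectral radius on $C^k$ was computed by Collet and Isola \cite{CI} and by Gundlach and Latushkin \cite{GuL}. As in that theory, our lower bounds come from test functions living at small scales. Bounds valid on large classes of spaces are known for expanding or partially expanding maps, when the map or the observables have discontinuities \cite{BCJ,BCC,BS}. J\'ez\'equel \cite{Je} discusses the sharpness of Kitaev's disc through examples of finite smoothness, built from symbolic systems, whose determinants are not entire. We know of no earlier matching lower bound for general Anosov diffeomorphisms.

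\smallskip
{\bf Thermodynamic formulas.} Put $d_m(x,y)=\max_{0\le k\le m}d(T^{-k}x,T^{-k}y)$ and
\begin{gather*}
g_m=\prod_{k=1}^mg\circ T^{-k},\qquad J_m=\prod_{k=1}^mJ^s\circ T^{-k},\\
\lambda_m(x)=\|DT^m|_{E^s(T^{-m}x)}\|,\qquad\nu_m(x)=\|DT^{-m}|_{E^u(x)}\|.
\end{gather*}
Thus $\LL_g^m\varphi=g_m\cdot\varphi\circ T^{-m}$, and $\lambda_m,\nu_m\le C\lambda_*^m$ for some $\lambda_*<1$. We use \emph{bounded distortion}: on a $d_m$-ball of small radius $\delta$, the Birkhoff sum of length $m$ of a H\"older function for $T^{-1}$ varies by at most $C\delta^\theta$, with $C,\theta>0$ independent of $m$.

For H\"older $g$ and $t,v\ge0$, \cite[Lemma 1.4]{BT2}, applied to $T^{-1}$, says that $\|g_m\max(\nu_m^t,\lambda_m^v)\|_{L_1(M)}^{1/m}\to Q^{t,v}$. Letting one exponent tend to infinity, and using also the weight $|g|^p$, we get
\begin{equation}\label{kit}
Q^u(t)=\limsup_m\|g_m\nu_m^t\|_{L_1(M)}^{1/m},\qquad Q_p^s(v)=\limsup_m\|g_m\lambda_m^v\|_{L_p(M)}^{1/m}.
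\end{equation}
In particular $Q^s_1\le Q^s_p$. The subadditive variational principle \cite{CFH} implies the following. If the $w_m>0$ are continuous with $w_{m+n}\le w_m\cdot w_n\circ T^{-m}$, and $E_m$ is $\delta$-separated for $d_m$, then
\begin{equation}\label{cfh}
\limsup_m\frac1m\log\sum_{x\in E_m}w_m(x)\le\sup_\mu\Bigl\{h_\mu+\lim_m\frac1m\int\log w_m\,d\mu\Bigr\}.
\end{equation}

{\bf Spectral tools.} We have $\ress(\LL)=\lim\|\LL^m\|_{ess}^{1/m}$, where $\|\cdot\|_{ess}$ is the distance to the compact operators \cite{Nu}. Suppose that the unit ball is precompact for a weaker norm $|\cdot|_w$, and that $\|\LL^m\varphi\|\le A_m\|\varphi\|+C_m|\varphi|_w$. Then $\ress(\LL)\le\liminf A_m^{1/m}$, by Hennion's theorem \cite{He}.

\section{The spaces $\UU^{t,s}_p$}\label{spaces}

\subsection{Definition}
Fix finitely many $C^\infty$ charts $\kappa_\omega$, from open subsets of $\R^d=\R^{d_s}\times\R^{d_u}$ onto sets $V_\omega\subset M$. Fix a $C^\infty$ partition of unity $\theta_\omega$ and compact neighbourhoods $K_\omega\subset V_\omega$ of $\supp\theta_\omega$. Let $\NN_\omega\subset\R^d$ be the closed cone of covectors which, read in the chart, annihilate $E^u(x)$ for some $x\in K_\omega$. Each chart carries a nonempty family $\FF_\omega$ of \emph{leaves} $\Gamma=\iota_\Gamma(\R^{d_s})$, where $\iota_\Gamma(y)=(y,\gamma(y))$. We use only the following features of the setting of \cite[\S3.2]{Ba1} and its correction.
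\begin{itemize}
\item[(F1)] $\FF_\omega$ is invariant under translations, and the $D\gamma$ are bounded in $C^\alpha$.
\item[(F2)] Leaves are uniformly transverse to $E^u$: there is $c>0$ such that $|D\iota_\Gamma(y)^{tr}\eta|\ge c|\eta|$ for all $\Gamma\in\FF_\omega$, $y\in\R^{d_s}$ and $\eta\in\NN_\omega$.
\item[(F3)] On $\kappa_\omega^{-1}(K_\omega\cap TK_{\omega'})$, if this set is nonempty, $\kappa_{\omega'}^{-1}T^{-1}\kappa_\omega$ agrees with a diffeomorphism $F_{\omega\omega'}$ of $\R^d$ which maps $\FF_\omega$ into $\FF_{\omega'}$, with $DF_{\omega\omega'}^{\pm1}$ bounded in $C^\alpha$.
\end{itemize}
Such data always exist. In small rescaled charts, adapted to the splitting and to an adapted metric, $T^{-1}$ is $C^r$-close to block-diagonal hyperbolic affine maps. The graph transform then preserves the family $\|D\gamma\|_{C^\alpha}\le1$.

Let $\chi:\R_+\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\Psi(\xi)=\chi(|\xi|)-\chi(2|\xi|)$. The Paley--Littlewood operators on $\R^d$ are $\Delta_0=\chi(|D|)$ and $\Delta_\ell=\Psi(2^{-\ell}D)$ for $\ell\ge1$. Those on $\R^{d_s}$ are denoted by $\Delta'_j$. In Sections~\ref{spaces} and \ref{compute} we fix $1\le p<\infty$ and $-\alpha<s<-t<0$, and we write
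$$\sigma=-s,\qquad v=|t+s|,\qquad\text{so that }t+v=\sigma<\alpha.$$
For a continuous rapidly decreasing function $u$ on $\R^d$, set
$$\|u\|_Y=\sup_{\Gamma\in\FF_\omega}\|u\circ\iota_\Gamma\|_{L_p},\qquad\|u\|_{X_{j_0}}=\sup_{\Gamma\in\FF_\omega}\sup_{j\ge j_0}2^{-j\sigma}\|\Delta_j'(u\circ\iota_\Gamma)\|_{L_p},$$
and $X=X_0$. Clearly $\|u\|_{X_{j_0}}\le C2^{-j_0\sigma}\|u\|_Y$. These seminorms are translation invariant, so they satisfy Young's inequality $\|k*u\|\le\|k\|_{L_1}\|u\|$.

\begin{definition}[\cite{Ba1}]
Put $\|u\|_\UU=\sup_\ell2^{\ell t}\|\Delta_\ell u\|_X$ and $\varphi_\omega=(\theta_\omega\varphi)\circ\kappa_\omega$. The space $\UU^{t,s}_p$ is the completion of $C^\infty(M)$ for $\|\varphi\|=\max_\omega\|\varphi_\omega\|_\UU$.
\end{definition}

We write $\|\cdot\|_{(p)}$ when $p$ must be displayed, $|\cdot|_w$ for the norm of $(C^\alpha)^*$, and $\langle z\rangle=1+|z|$.

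\subsection{Elementary properties}

\begin{lemma}\label{basic}
Let $u\in C^\alpha$ be supported in a fixed compact set $K$.
\begin{itemize}
\item[(a)] $\|\Delta_\ell u\|_Y\le C2^{\ell\sigma}\|\Delta_\ell u\|_X\le C2^{\ell v}\|u\|_\UU$.
\item[(b)] $\|u\|_\UU\le C\|u\|_{C^t}$, and $\|u\|_{(C^{v'})^*}\le C_{v'}\|u\|_\UU$ for $v'>v$.
\item[(c)] $\|\Delta_\ell u\|_Y\le C_\ell|u|_w$. If $\vartheta$ is bounded and equal to $1$ near $K$, then $\|(1-\vartheta)\Delta_\ell u\|_Y\le C_{N,\vartheta}2^{-N\ell}|u|_w$ for all $N$.
\item[(d)] $\|u\|_{(1)}\le C\|u\|_{(p)}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $w=\Delta_\ell u$. Young's inequality gives $\|\nabla w\|_Y\le C2^\ell\|w\|_Y$, so $\|\Delta'_j(w\circ\iota_\Gamma)\|_{L_p}\le C2^{\ell-j}\|w\|_Y$ for $j\ge1$. Summing over $j$,
$$\|w\|_Y\le C2^{(\ell+k)\sigma}\|w\|_X+C2^{-k}\|w\|_Y,$$
and a large fixed $k$ gives (a).

For $\beta>0$ we have $|\Delta_\ell u(z)|\le C2^{-\ell\beta}\langle z\rangle^{-d-1}\|u\|_{C^\beta}$, which gives the first part of (b). The vertical translates of a leaf foliate $\R^d$, so the $L_p$ norm of a function on any unit cube is at most a constant times its $Y$ norm. Pairing the dyadic pieces of $u$ with those of a compactly supported $C^{v'}$ function, and using (a), gives the second part.

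Claim (c) follows from the decay of the kernel of $\Delta_\ell$ and of its derivatives. For (d), take a cutoff $\vartheta\in C_c^\infty(\R^{d_s})$ equal to $1$ near the projection of $K$. Multiplication by $\vartheta$ maps $B^s_{p,\infty}(\R^{d_s})$ to $B^s_{1,\infty}(\R^{d_s})$, and (b), (c) control the remainder.
\end{proof}

By (b), $\UU^{t,s}_p$ satisfies \eqref{reg}, and its unit ball is precompact for $|\cdot|_w$. (It injects into distributions because, by (c), the norm is lower semicontinuous for $|\cdot|_w$.) Note also that $\LL_g$ preserves $C^\alpha$ and is bounded for $|\cdot|_w$.

\section{Computing the essential spectral radius on $\UU^{t,s}_p$}\label{compute}

\begin{theorem}[Exact formula]\label{main}
Let $g\in C^{r-1}(M)$, $1\le p<\infty$ and $-(r-1)<s<-t<0$. Then $\LL_g$ extends boundedly to $\UU^{t,s}_p$, and
$$\ress(\LL_g|_{\UU^{t,s}_p})=\max\{Q^u(t),\,Q^s_p(|t+s|)\}.$$
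In particular, $\ress(\LL_g|_{\UU^{t,s}_1})=Q^{t,|t+s|}$.
\end{theorem}

\subsection{The local Lasota--Yorke lemma}
Let $F$ be a composition of maps from (F3), starting in the chart $\omega$. Let $f\in C^\alpha(\R^d)$ have compact support, and put $\MM u=f\cdot u\circ F$. For $\Gamma\in\FF_\omega$, define the diffeomorphism $G_\Gamma$ of $\R^{d_s}$ by $F\circ\iota_\Gamma=\iota_{F(\Gamma)}\circ G_\Gamma$. Let $A,\lambda,\nu>0$ be such that, for all $\Gamma$, all $z=\iota_\Gamma(y)\in\supp f$ and all $\xi$,
\begin{equation}\label{rates}
\frac{|f(z)|}{|\det DG_\Gamma(y)|^{1/p}}\le A,\quad\|DG_\Gamma(y)^{-1}\|\le\lambda,\quad\dist(DF_z^{tr}\xi,\NN_\omega)\le\nu|\xi|.
\end{equation}
Then $\|\MM u\|_Y\le A\|u\|_Y$. Let $\|\MM\|_{j_0}$ be the best constant in the inequality $\|\MM u\|_{X_{j_0}}\le\|\MM\|_{j_0}\|u\|_X$. Constants $C$ do not depend on $\MM$, while constants $C_\MM$ may.

\begin{lemma}[Local Lasota--Yorke estimate]\label{LY}
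For compactly supported $u\in C^\alpha$ we have $\|\MM u\|_\UU\le C_\MM\|u\|_\UU$. There is $L=L(\MM)$ such that, for all $\ell\ge L$ and $j_0\ge0$,
$$2^{\ell t}\|\Delta_\ell\MM u\|_{X_{j_0}}\le C\bigl(A\lambda^v+\nu^t\|\MM\|_{j_0}\bigr)\|u\|_\UU.$$
\end{lemma}

As in \cite{Ba1,BT1}, the proof uses cones in the cotangent space. The new point is to cut the frequencies of $u$ at two thresholds, $\lambda2^\ell$ and $2^\ell/\nu$. The strongest contraction rate then never appears.

Choose $c_1>0$ so small that (F2) holds, with $c/2$ in place of $c$, on the cone $\dist(\eta,\NN_\omega)\le2c_1|\eta|$. Let $q$ be supported in this cone, smooth away from $0$, homogeneous of degree $0$, and equal to $1$ where $\dist(\eta,\NN_\omega)\le c_1|\eta|$. For $\ell\ge1$, put $\Delta_\ell^-=(\Psi q)(2^{-\ell}D)$ and $\Delta^+_\ell=\Delta_\ell-\Delta^-_\ell$.

\begin{sublemma}\label{sub}
There is $\ell_0$, independent of $\MM$, such that
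\begin{align}
\|\Delta^-_\ell w\|_X&\le C\|w\|_{X_{\ell-\ell_0}}+C2^{-\ell\alpha}\|w\|_Y,\label{cone}\\
\|\MM\|_{j_0}&\le CA\lambda^\sigma+C_\MM2^{-j_0\sigma}.\label{leaf}
\end{align}
\end{sublemma}

The proofs are postponed to \S\ref{proofs}.

\subsection{Proof of the upper bound}
Fix $\epsilon>0$ and put $\hat g_m=\prod_{k=1}^m(|g|+\epsilon)\circ T^{-k}$. Constants $C$ may depend on $\epsilon$, but not on $m$.

\smallskip
{\bf A partition of unity.} Take $\delta$ so small that $20\delta$ is an expansivity constant and each $K_\omega$ contains the $10\delta$-neighbourhood of $\supp\theta_\omega$. Let $E_m$ be a maximal $\delta$-separated set for $d_m$.

A $d_m$-ball of radius $10\delta$ contains at most $C$ points of $E_m$. Indeed, by expansivity there is $k_0$, independent of $m$, such that two points of this ball are less than $\delta$ apart at all times in $[k_0,m-k_0]$. So they must be separated at one of the boundedly many other times.

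Let $\beta:M\times M\to[0,1]$ be smooth, equal to $1$ at distance $\le\delta$ and to $0$ at distance $\ge2\delta$. For $x\in E_m$ put
$$\beta_x(y)=\prod_{k=0}^m\beta(T^{-k}x,T^{-k}y),\qquad\Theta_x=\beta_x\Big/\sum_{x'\in E_m}\beta_{x'}.$$
The denominator is at least $1$, and $\Theta_x$ is supported in the closed $d_m$-ball $B_x$ of radius $2\delta$ about $x$.

Fix $\omega$ and $\omega'$. Keep only those $x$ for which $B_x$ meets $\supp\theta_\omega$ and $T^{-m}B_x$ meets $\supp\theta_{\omega'}$. Put $\omega_0=\omega$ and $\omega_m=\omega'$, and choose $\omega_k$ with $T^{-k}x\in\supp\theta_{\omega_k}$ for $0<k<m$. The composition $F$ of the $F_{\omega_{k-1}\omega_k}$ represents $T^{-m}$ on the $d_m$-ball of radius $5\delta$ about $x$. Let $\MM_x$ be associated with $F$ and $f=(\theta_\omega\Theta_xg_m)\circ\kappa_\omega$. Then
$$(\LL_g^m\varphi)_\omega=\sum_{\omega'}\sum_x\MM_x\varphi_{\omega'}.$$
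By Lemma~\ref{LY}, $\LL_g$ is bounded.

By (F2), the projection from the tangent space of a leaf to $E^s$, along $E^u$, is uniformly invertible, and this projection commutes with $DT^{-m}$. Also, $(DT^{-m})^{tr}$ has norm at most $C\nu_m$ on the annihilator of $E^s$. So \eqref{rates} holds for $\MM_x$ with
$$A_x=C\hat g_m(x)J_m(x)^{1/p},\qquad\lambda_x=C\sup_{B_x}\lambda_m,\qquad\nu_x=C\sup_{B_x}\nu_m.$$
We need one more estimate, also proved in \S\ref{proofs}.

\begin{sublemma}\label{dist}
If $p=1$, then $\|\MM_x\|_0\le C\hat g_m(x)J_m(x)$.
\end{sublemma}

{\bf Thermodynamic sums.} Put
$$Z^u_m=\sum_{x\in E_m}\hat g_m(x)J_m(x)\nu_x^t,\qquad Z^s_{m,p}=\Bigl(\sum_{x\in E_m}\hat g_m(x)^pJ_m(x)\lambda_x^{pv}\Bigr)^{1/p}.$$
The points of the $B_x$ where the suprema are attained can be split into at most $C$ sets which are $\delta$-separated for $d_m$. By bounded distortion and \eqref{cfh}, the growth rates of $Z^u_m$ and $Z^s_{m,p}$ are at most $Q^u(t)$ and $Q^s_p(v)$, computed for the weight $|g|+\epsilon$. As $\epsilon\to0$, these two numbers decrease to their values for $g$. Indeed, we are maximising a decreasing family of upper semicontinuous functions on the compact set of invariant measures. So, given $\rho>\max\{Q^u(t),Q^s_p(v)\}$, we may choose $\epsilon$ such that $Z^u_m$, $Z^s_{m,1}$ and $Z^s_{m,p}$ are all $o(\rho^m)$.

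\smallskip
{\bf The case $p=1$.} For large $\ell$, sum Lemma~\ref{LY} over $x$, with $j_0=0$, and use Sublemma~\ref{dist}. For the other $\ell$, use Lemma~\ref{basic}(c). This gives
\begin{equation}\label{LY1}
\|\LL_g^m\varphi\|_{(1)}\le C(Z^u_m+Z^s_{m,1})\|\varphi\|_{(1)}+C_m|\varphi|_w,
\end{equation}
and Hennion's theorem gives $\ress\le\rho$.

\smallskip
{\bf The case $p>1$.} Fix $m$. By \eqref{leaf}, $\|\MM_x\|_{j_0}\le CA_x\lambda_x^\sigma$ for all $x$ if $j_0$ is large. Since $\lambda_x,\nu_x\le C$, Lemma~\ref{LY} shows that, for $j\ge j_0$ and $\ell\ge L$, the function
$$w_x=2^{\ell t-j\sigma}\Delta_j'\bigl((\Delta_\ell\MM_x\varphi_{\omega'})\circ\iota_\Gamma\bigr)$$
has $L_p$ norm at most $CA_x\lambda_x^v\|\varphi\|_{(p)}$.

Let $B_x'$ be the open $d_m$-ball of radius $3\delta$ about $x$, read in the chart. Outside $\iota_\Gamma^{-1}(B'_x)$, the $L_p$ norm of $w_x$ is at most $C_m(2^{-j}+2^{-\ell})\|\varphi\|_{(p)}$. To see this, take $\vartheta\in C_c^\infty(B_x')$ equal to $1$ near $\supp f$. The contribution of $(1-\vartheta)\Delta_\ell\MM_x\varphi_{\omega'}$ is covered by Lemma~\ref{basic}(c). The remaining contribution at $y\notin\iota_\Gamma^{-1}(B_x')$ is the pairing of $2^{\ell t}(\Delta_\ell\MM_x\varphi_{\omega'})\circ\iota_\Gamma$, which is bounded in $B^s_{p,\infty}$, with a test function supported in a fixed compact set. This test function has $C^\alpha$ norm at most $C_m2^{-j}\langle y\rangle^{-d-1}$, and $\alpha>\sigma$.

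The sets $B_x'$ have bounded overlap. Increasing $j_0$ and $L$, we obtain $\|\sum_xw_x\|_{L_p}\le CZ^s_{m,p}\|\varphi\|_{(p)}$. For $j<j_0$ we use Bernstein's inequality $\|\Delta'_jw\|_{L_p}\le C_j\|\Delta_j'w\|_{L_1}$, and for $\ell<L$ we use Lemma~\ref{basic}(c). Hence
\begin{equation}\label{LYp}
\|\LL_g^m\varphi\|_{(p)}\le CZ^s_{m,p}\|\varphi\|_{(p)}+C_m\|\varphi\|_{(1)}.
\end{equation}
Fix $m$ such that the leading constants in \eqref{LY1} and \eqref{LYp} are at most $\rho^m$. Iterating both inequalities and using Lemma~\ref{basic}(d), we get
$$\|\LL_g^{km}\varphi\|_{(p)}\le C_mk\rho^{km}\|\varphi\|_{(p)}+C_{m,k}|\varphi|_w.$$
Again $\ress\le\rho$.\qed

\subsection{Proving Lemma~\ref{LY} and the sublemmas}\label{proofs}

\begin{proof}[Proof of Lemma~\ref{LY}]
Assume $\|u\|_\UU=1$. Let $n_2$ be the largest integer with $\nu2^{n_2+1}\le c_12^{\ell-2}$, and let $n_1=\min\{n_2,\lfloor\log_2(\lambda2^\ell)\rfloor\}$. Both are positive for large $\ell$. Write $u=u_1+u_2+u_3$, where the three terms are the sums of the $\Delta_nu$ over $n\le n_1$, over $n_1<n\le n_2$, and over $n>n_2$. Put $u'=u_1+u_2$.

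First, $\|u_3\|_X\le C2^{-n_2t}$, so that
$$2^{\ell t}\|\Delta_\ell\MM u_3\|_{X_{j_0}}\le C\nu^t\|\MM\|_{j_0}.$$

Next, $\|u'\|_Y\le C_\MM2^{\ell v}$ by Lemma~\ref{basic}(a). The Fourier transform of $u'$ is supported in $2^\ell\Sigma$, where $\Sigma=\{|\xi|\le c_1/(4\nu)\}$. By \eqref{rates}, $DF_z^{tr}\Sigma$ lies within $c_1/4$ of $\NN_\omega$ for $z\in\supp f$, whereas the support of $\Psi(1-q)$ is at distance at least $c_1/2$ from $\NN_\omega$. Apply Lemma~\ref{NS} with $H=F$, and take the $L_p$ norm along $\Gamma$. Since the translates of $F(\Gamma)$ are leaves, we get
$$2^{\ell t}\|\Delta_\ell^+\MM u'\|_Y\le C_\MM2^{\ell(t-\alpha)}\|u'\|_Y\le C_\MM2^{-\ell(\alpha-\sigma)}.$$

Finally, \eqref{cone} gives
$$2^{\ell t}\|\Delta^-_\ell\MM u'\|_X\le C2^{\ell t}\bigl(\|\MM u_1\|_{X_{\ell-\ell_0}}+\|\MM u_2\|_{X_{\ell-\ell_0}}\bigr)+C_\MM2^{-\ell(\alpha-\sigma)}.$$
By Lemma~\ref{basic}(a),
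$$\|\MM u_1\|_{X_{\ell-\ell_0}}\le C2^{-\ell\sigma}A\|u_1\|_Y\le CA2^{-\ell\sigma}(\lambda2^\ell)^v=CA\lambda^v2^{-\ell t}.$$
If $u_2\ne0$, then $2^{n_1}\ge\lambda2^{\ell-1}$. So, for large $\ell$, \eqref{leaf} gives
$$\|\MM u_2\|_{X_{\ell-\ell_0}}\le CA\lambda^\sigma\|u_2\|_X\le CA\lambda^\sigma(\lambda2^\ell)^{-t}=CA\lambda^v2^{-\ell t}.$$
Since $\sigma<\alpha$, the error terms are smaller than $A\lambda^v$ for large $\ell$. This proves the second claim. The first follows, using $\|\Delta_\ell\MM u\|_X\le C\|\MM\|_0\|u\|_X\le C_\MM$ for $\ell<L$.
\end{proof}

\begin{proof}[Proof of Sublemma~\ref{sub}]
In \eqref{cone}, the terms $j\ge\ell-\ell_0$ are bounded by Young's inequality. On $\Sigma=\supp(\Psi q)$ we have $|D\iota_\Gamma^{tr}\eta|\ge c/4$. Put $a=\chi(16|\cdot|/c)$. For a suitable $\ell_0$, we have $\Delta'_j=\Delta_j'a(2^{-\ell}D)$ whenever $j<\ell-\ell_0$. Lemma~\ref{NS}, with $H=\iota_\Gamma$ and $f=1$, bounds these terms by $C2^{-\ell\alpha}\|w\|_Y$.

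For \eqref{leaf}, let $\|u\|_X=1$. Put $w=u\circ\iota_{F(\Gamma)}$ and $f_\Gamma=f\circ\iota_\Gamma$, so that $\|\Delta'_iw\|_{L_p}\le2^{i\sigma}$ and $(\MM u)\circ\iota_\Gamma=f_\Gamma\cdot w\circ G_\Gamma$. Given $j$, let $i_0\ge0$ be minimal with $2^{i_0}\ge16\lambda2^j$. Then
$$\sum_{i\le i_0}\|f_\Gamma\cdot(\Delta_i'w)\circ G_\Gamma\|_{L_p}\le CA2^{i_0\sigma}\le CA\bigl(1+(\lambda2^j)^\sigma\bigr).$$
For $i>i_0$ we have $\Delta_j'=\Delta'_ja(2^{-i}D)$, now with $a=\chi(8\lambda|\cdot|)$. On $\supp f_\Gamma$ we have $|DG_\Gamma^{tr}\eta|\ge1/(2\lambda)$ for $|\eta|\ge1/2$. So Lemma~\ref{NS}, with $H=G_\Gamma$, gives
$$\|\Delta'_j(f_\Gamma\cdot(\Delta_i'w)\circ G_\Gamma)\|_{L_p}\le C_\MM2^{-i(\alpha-\sigma)},$$
uniformly in $\Gamma$. Sum over $i$ and multiply by $2^{-j\sigma}$.
\end{proof}

\begin{proof}[Proof of Sublemma~\ref{dist}]
This is a distortion argument of the type used in \cite{GL}. Let $\Gamma_0=\Gamma$ and $\Gamma_k=F_{\omega_{k-1}\omega_k}(\Gamma_{k-1})$. Let $H_k$ be the inverse map $\Gamma_k\to\Gamma_{k-1}$ in graph coordinates. The $DH_k^{\pm1}$ are uniformly bounded in $C^\alpha$. Put $P_k=H_{k+1}\circ\dots\circ H_m$, so that $P_0=G_\Gamma^{-1}$, and
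$$B=(f\circ\iota_\Gamma\circ P_0)\,|\det DP_0|.$$

Fix $y_0\in\supp B$. As long as $\iota_\Gamma(P_0y)$ stays in the $d_m$-ball of radius $5\delta$ about $x$, the $H_k$ represent $T$. Then any product of $n$ consecutive factors of $DP_0(y)=\prod_kDH_k(P_ky)$ has norm at most $C\lambda_*^n$. Moving along segments, we see that this holds on a ball $D_0$ about $y_0$ whose radius does not depend on $m$, $x$ or $\Gamma$. We claim that, with $\alpha'=\min(1,\alpha)$, and for $a\in C^\alpha$,
\begin{equation}\label{contr}
\begin{gathered}
\|DP_k\|_{C^\alpha(D_0)}\le C\lambda_*^{m-k},\\
\|a\circ P_k-a(P_ky_0)\|_{C^\alpha(D_0)}\le C\|a\|_{C^\alpha}\lambda_*^{\alpha'(m-k)}.
\end{gathered}
\end{equation}
We argue by induction on the regularity $\beta\le\alpha$, using submultiplicative norms. The first bound holds in $C^0$. The first bound in $C^{\max(\beta-1,0)}$ implies the second in $C^\beta$. Apply the latter to $a=DH_i$, and expand $DP_k=\prod_{i>k}(DH_i(P_iy_0)+e_i)$. We get $\|DP_k\|_{C^\beta}\le C\lambda_*^{m-k}\prod_i(1+C\|e_i\|_{C^\beta})$, and the norms of the $e_i$ are summable. This proves \eqref{contr}.

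Consequently, if the $a_k$ are uniformly $C^\alpha$, then
$$\Bigl\|\prod_ka_k\circ P_k\Bigr\|_{C^\alpha(D_0)}\le\prod_k\bigl(|a_k(P_ky_0)|+C\lambda_*^{\alpha'(m-k)}\bigr).$$
Apply this to $g_m$, to $|\det DP_0|$, to $\theta_\omega$, and to the boundedly many $\beta_{x'}$ which do not vanish on $D_0$. We obtain $\|B\|_{C^\alpha(D_0)}\le C\tilde A$, where $\tilde A=\hat g_m(x)J_m(x)$.

Now let $\phi=2^{-j\sigma}\Delta'_j\phi_0$ with $\|\phi_0\|_{L_\infty}\le1$, and put $\tilde\phi=B\cdot\phi\circ P_0$. Since $y_0$ was arbitrary, $\|\tilde\phi\|_{L_\infty}\le C\tilde A2^{-j\sigma}$ and $\|\tilde\phi\|_{C^\alpha}\le C\tilde A2^{j(\alpha-\sigma)}$. If $\|u\|_X=1$, then
$$\Bigl|\int\phi\cdot(\MM_xu)\circ\iota_\Gamma\Bigr|=\Bigl|\int\tilde\phi\cdot u\circ\iota_{\Gamma_m}\Bigr|\le C\tilde A\sum_i2^{(i-j)\sigma}\min\{1,2^{(j-i)\alpha}\}\le C\tilde A.$$
Taking the supremum over $\phi_0$, $j$ and $\Gamma$ ends the proof.
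\end{proof}

\subsection{Proof of the lower bound}
Put $[\varphi]_\ell=\max_\omega2^{\ell t}\|\Delta_\ell\varphi_\omega\|_X\le\|\varphi\|$. Since $C^\infty$ is dense, $[\varphi]_\ell\to0$ uniformly on compact subsets of $\UU^{t,s}_p$. So any sequence with $\limsup_\ell\|\varphi^\ell\|\le C$ satisfies
$$\limsup_\ell\,[\LL_g^m\varphi^\ell]_\ell\le C\|\LL_g^m\|_{ess}.$$
For each $m$ we construct two such sequences. They make the left-hand side at least $C^{-1}\|g_m\nu_m^t\|_{L_1}$ and $C^{-1}\|g_m\lambda_m^v\|_{L_p}$ respectively, with $C$ independent of $m$. By \eqref{kit}, this will prove the theorem.

Write $\hbar=2^{-\ell}$. If $b$ is continuous with compact support and $\phi$ is real and $C^1$, dominated convergence gives, uniformly on $\R^d$,
\begin{equation}\label{wkb}
\Delta_\ell(be^{i\phi/\hbar})=\Psi(D\phi)\,be^{i\phi/\hbar}+o(1)\qquad(\ell\to\infty).
\end{equation}
Recall that $\Psi\ge0$, and that $\Psi=1$ on the unit sphere. We omit $\kappa_\omega$ from the notation.

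\smallskip
{\bf The unstable term.} By Fubini's theorem, there are $\omega$ and $\Gamma\in\FF_\omega$ such that
$$I:=\int(\theta_\omega|g_m|\nu_m^t)\circ\iota_\Gamma\,dy\ge C^{-1}\|g_m\nu_m^t\|_{L_1}.$$
Let $z\in\Gamma$ with $\theta_\omega g_m(z)\neq0$. Consider the functions $\phi(y,y')=\zeta\cdot(y'-\gamma(y))$, with $\zeta\in\R^{d_u}$. They vanish on $\Gamma$. Both $\Gamma$ and $T^{-m}\Gamma$ are uniformly transverse to $E^u$, by (F2) and (F3). So their conormal covectors have norms comparable with those of their restrictions to $E^u$, and the restriction can be prescribed freely. Hence we can choose $\zeta$ such that
$$|D\phi(z)|=1,\qquad|D(\phi\circ T^m)(T^{-m}z)|\le C/\nu_m(z).$$

By Vitali's covering theorem, there are finitely many such pairs $(z_k,\phi_k)$, and smooth functions $0\le b_k\le1$ with disjoint supports near the $z_k$, such that $\{\sum b_k=1\}$ carries half of $I$. We take the supports so small that, on $\supp b_k$, we have $\Psi(D\phi_k)\ge1/2$, the bound on $D(\phi_k\circ T^m)$ persists, and $\theta_\omega$, $g_m$, $\nu_m^t$ have relative variation below $1/10$. Choose $|c_k|=1$ with $c_kg_m(z_k)>0$, and put
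$$\varphi^\ell=\Bigl(\sum_kc_k(\hbar\nu_m(z_k))^tb_ke^{i\phi_k/\hbar}\Bigr)\circ T^m.$$
For large $\ell$, the derivatives of order $n\le\lceil t\rceil<r$ of the $k$-th term are bounded by $C(\hbar\nu_m(z_k))^{t-n}$. By interpolation and disjointness of the supports, $\|\varphi^\ell\|\le C\|\varphi^\ell\|_{C^t}\le C$.

Now apply \eqref{wkb} to $(\LL_g^m\varphi^\ell)_\omega$, and integrate along $\Gamma$ against a fixed smooth cutoff equal to $1$ on the projection of the chart. All the phases vanish on $\Gamma$. So the real part of the integral is at least $\hbar^t(I/C-o(1))$, while its modulus is at most $C\hbar^t[\LL_g^m\varphi^\ell]_\ell$. This is the first estimate.

\smallskip
{\bf The stable term.} Choose $\omega$ with $\|\theta_\omega g_m\lambda_m^v\|_{L_p}\ge C^{-1}\|g_m\lambda_m^v\|_{L_p}$. For $z\in\supp\theta_\omega$, there is a real $\phi\in C^\infty(M)$ whose differential $\xi$ at $T^{-m}z$ annihilates $E^u$, such that $|\xi|$ is comparable with $\lambda_m(z)$ and $|D(\phi\circ T^{-m})(z)|=1$ in the chart. As before, choose finitely many such triples $(z_k,\phi_k,\xi_k)$, and smooth $0\le b_k\le1$ with small disjoint supports near the $T^{-m}z_k$, such that $T^m\{\sum b_k=1\}$ carries half of $\int|\theta_\omega g_m\lambda_m^v|^p$. Put
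$$\varphi^\ell=\sum_k(|\xi_k|/\hbar)^vb_ke^{i\phi_k/\hbar}.$$

Read the $k$-th term in a chart $\omega'$. If the supports are small, $D\phi_k$ is comparable with $|\xi_k|$ and lies in the interior of $\{q=1\}$. The amplitude and the phase are $C^\infty$. So, by ordinary non-stationary phase, the image of this term under $\Delta_n^+$ has $Y$ norm $O((\hbar2^{-n})^N)$ for all $N$. The same holds for $\Delta_n$, unless $2^n\hbar/|\xi_k|\in[1/C,C]$. The sum $w$ of the terms satisfying this last condition has $\|w\|_Y\le C2^{nv}$, because the supports are disjoint. By \eqref{cone},
$$2^{nt}\|\Delta^-_nw\|_X\le C2^{n(t-\sigma)}\|w\|_Y\le C.$$
Thus $\limsup\|\varphi^\ell\|\le C$.

On the other hand, by \eqref{wkb}, the $L_p$ norm of $\Delta_\ell(\LL^m_g\varphi^\ell)_\omega$ on a fixed compact set is at least $\hbar^{-v}(C^{-1}\|g_m\lambda_m^v\|_{L_p}-o(1))$. By Fubini's theorem and Lemma~\ref{basic}(a), it is at most $C\hbar^{-v}[\LL_g^m\varphi^\ell]_\ell$. This is the second estimate, and Theorem~\ref{main} is proved.\qed

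\section{A lower bound on all spaces of given regularity}\label{prescribed}

\begin{theorem}[Spaces of given regularity]\label{univ}
Assume that $g\in C^{r-1}(M)$ does not vanish, and let $t,v>0$. If $\BB$ is a space for $\LL_g$ with continuous inclusions \eqref{reg}, then
$$\ress(\LL_g|_\BB)\ge\exp\sup_\mu\Bigl\{h_\mu+\int\log(|g|J^s)\,d\mu-\min\{t\chi_\mu(DT),v\chi_\mu(DT^{-1})\}\Bigr\}.$$
If $d=2$, the right-hand side is $Q^{t,v}$.
\end{theorem}

On surfaces, it follows that $\ress=Q^{t,v}$ also on the spaces of \cite{BT2}, when $g$ does not vanish. The proof of the theorem uses the following observation.

\begin{lemma}\label{ball}
Let $S=T^{\pm1}$, let $u$ be H\"older, and put $R_n=\exp(-\sum_{k<n}u\circ S^k)$. Assume that $\|DS^k\|\le C/R_k$ and $R_n\le CR_k$ for $k\le n$. If $\eta$ is small and $d(x,y)\le\eta R_n(x)$, then $d(S^kx,S^ky)\le C\eta$ for $0\le k\le n$.
\end{lemma}

\begin{proof}
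Move $y$ along a minimal geodesic, starting at $x$. As long as its first $n$ iterates stay within a small fixed $\delta$ of those of $x$, bounded distortion gives $\|DS^k_y\|\le C/R_k(x)$. So the distances are at most $C\eta$. If $C\eta<\delta$, they never reach $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{univ}]
The right-hand side is continuous in $(t,v)$, so we may assume that $C^t\subset\BB\subset(C^v)^*$. Let $\rho>\ress$. There is a spectral projector $\Pi$ of finite rank with $\|\LL_g^n(1-\Pi)\|\le C\rho^n$. Choose a smooth $\varphi\ne0$ with $\Pi\varphi=0$. Then
\begin{equation}\label{decay}
\Bigl|\int\psi\,\LL_g^n\varphi\Bigr|\le C\rho^n\|\psi\|_{C^v}\qquad\text{for all }\psi\in C^\infty.
\end{equation}

For large $m$, the H\"older function $u=\frac1m\log\|DT^{-m}\|$ is positive. It satisfies the assumptions of Lemma~\ref{ball} for $S=T^{-1}$, as one sees by averaging over the $m$ ways of cutting an orbit into blocks of length $m$. Let $O$ be an open ball on which $|\varphi|$ is bounded below, and fix a small $\eta$. For $x\in T^nO$, the lemma and bounded distortion show that $\LL_g^n\varphi$ and $R_n$ have relative variation at most $1/2$ on $B(x,5\eta R_n(x))$.

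Choose finitely many disjoint balls $B(x_k,r_k)$, with $x_k\in T^nO$ and $r_k=\eta R_n(x_k)$, whose fivefold enlargements cover $T^nO$. Let $b_k\ge0$ be standard bump functions on these balls. For $|c_k|=1$, the function $\psi=\sum c_kr_k^vb_k$ has $C^v$ norm at most $C$. For suitable $c_k$, \eqref{decay} gives
$$\int_{T^nO}|g_n|R_n^v\,dx\le C\sum_kr_k^{v+d}|g_n(x_k)|\le C\rho^n.$$

Let $P$ be the pressure and $\mu_0$ the Gibbs state of $\log(|g|J^s)-vu$. For small $\delta$, the $d_n$-ball of radius $\delta$ about $x$ has volume comparable with $J_n(x)$, and $\mu_0$-measure comparable with $e^{-nP}|g_n|J_nR_n^v(x)$ (see \cite{Bo}). Let $O'$ be a ball whose $\delta$-neighbourhood lies in $O$. Summing over a maximal $\delta$-separated subset of $T^nO'$, we get
$$0<\mu_0(O')=\mu_0(T^nO')\le Ce^{-nP}\int_{T^nO}|g_n|R^v_n\,dx.$$
Hence $\log\rho\ge P\ge h_\mu+\int(\log(|g|J^s)-vu)\,d\mu$ for every ergodic $\mu$. As $m\to\infty$, $\int u\,d\mu\to\chi_\mu(DT^{-1})$. This gives the bound involving $v$.

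For the bound involving $t$, choose a smooth $\psi\ne0$ which annihilates the range of $\Pi$. Then $|\int\psi\,\LL_g^n\varphi|\le C\rho^n\|\varphi\|_{C^t}$ for all smooth $\varphi$. The formal adjoint of $\LL_g$ is the transfer operator of $T^{-1}$ with weight $(g|\det DT|)\circ T^{-1}$. The potential attached to it has the same integrals as $\log(|g|J^s)$ for all invariant measures. So the same argument applies, with $T^{-1}$ and $t$ in place of $T$ and $v$.

If $d=2$, then $\chi_\mu(DT)=-\chi_\mu(DT^{-1}|_{E^u})$ and $\chi_\mu(DT^{-1})=-\chi_\mu(DT|_{E^s})$.
\end{proof}

\section{Generic optimality among all spaces, on surfaces}\label{all}

\begin{theorem}[No space does better]\label{generic}
Let $d=2$.
\begin{itemize}
\item[(a)] Fix $T$. For $g$ in a residual subset of the nowhere vanishing $C^{r-1}$ weights, $\rho_*(T,g)=Q_{r-1}$, and the Taylor series of $d_g$ has radius of convergence exactly $1/Q_{r-1}$. The same holds within the positive weights.
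\item[(b)] For $T$ in a residual subset of the $C^r$ Anosov diffeomorphisms of $M$, and $g=|\det DT|^{-1}$, we have $\rho_*(T,g)=Q_{r-1}$.
\end{itemize}
In both cases $\rho_*$ is the infimum of $\ress$ over the spaces $\UU^{t,s}_1$.
\end{theorem}

The idea is to perturb on many small discs, chosen so that each relevant orbit of length $n$ meets them at most once. We can then change the correlations at time $n$, or one Taylor coefficient of $d_g$, by a prescribed amount.

\subsection{A family of non-recurrent discs}
Fix $T$ and a nowhere vanishing $g$. Put $\phi=\log(|g|J^s)$, $J^u=|\det DT|_{E^u}|$ and $Q=Q_\alpha$. The numbers $\log Q^u(t)$ and $\log Q^s_1(v)$ are the pressures of $\phi-t\log J^u$ and $\phi+v\log J^s$. They are continuous, strictly decreasing, and equal at $0$. So there are $t,v>0$ with $t+v=\alpha$ and $Q^u(t)=Q^s_1(v)=Q$. The corresponding Gibbs states $\mu_1,\mu_2$ are ergodic and have no atoms. With $\chi_1=\int\log J^u\,d\mu_1>0$ and $\chi_2=-\int\log J^s\,d\mu_2>0$, we have
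\begin{equation}\label{eq}
h_{\mu_1}+\int\phi\,d\mu_1=\log Q+t\chi_1,\qquad h_{\mu_2}+\int\phi\,d\mu_2=\log Q+v\chi_2.
\end{equation}

Fix an integer $N$ and a small $\epsilon>0$. Take two distinct periodic orbits, with disjoint neighbourhoods $O_+,O_-$ of measure less than $\epsilon/10$ for both $\mu_1$ and $\mu_2$. Choose non-periodic points $p_0^+,\dots,p^+_N$, on distinct orbits, in the stable set of the first periodic orbit. Choose $p_0^-,\dots,p_N^-$ likewise in the unstable set of the second. Take $\delta$ so small that $O_\pm$ contain the $10\delta$-neighbourhoods of the periodic orbits and that, for $k\ge0$,
\begin{equation}\label{sep}
d(T^{\pm k}p_j^\pm,p^\pm_{j'})>10\delta\quad\text{unless }k=0\text{ and }j=j'.
\end{equation}

Let $a$ be a large integer, and put $b=\lfloor a\chi_1/\chi_2\rfloor$ and $L=\lceil\epsilon(a+b)\rceil$. If $\delta$ is small enough, Birkhoff's theorem and Katok's entropy formula \cite{Ka} provide an $(a,5\delta)$-separated set $\mathcal A_1$ for $T$ with at least $e^{a(h_{\mu_1}-\epsilon)}$ points, at which the time-$a$ averages of $\phi$, $\log J^u$ and $1_{O_+\cup O_-}$ are within $\epsilon/10$ of their $\mu_1$-means. Let $\mathcal A_2$ be the analogous set for $T^{-1}$, $b$ and $\mu_2$, with $\log J^s$ in place of $\log J^u$.

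The map $T$ is mixing, so it has Bowen's specification property \cite[\S18.3]{KH}: orbit segments separated by gaps of at least $\tau=\tau(\delta)$ steps are $\delta$-shadowed by a periodic orbit, of any period that leaves such a gap at the end. Put
$$a'=a+2\tau,\qquad b'=b+2\tau,\qquad n=a'+b',\qquad n'=n+2L+\tau.$$
For each $(i,j,z_1,z_2)$ with $0\le i,j\le N$, $z_1\in\mathcal A_1$ and $z_2\in\mathcal A_2$, we obtain a point $x=T^{n'}x$, said to be of \emph{type} $(i,j)$, such that
\begin{align*}
d(T^{\tau+l}x,T^lz_1)&\le\delta\quad(0\le l<a),&d(T^{a'+l}x,T^lp_j^+)&\le\delta\quad(0\le l\le L),\\
d(T^{-\tau-l}x,T^{-l}z_2)&\le\delta\quad(0\le l<b),&d(T^{-b'-l}x,T^{-l}p_i^-)&\le\delta\quad(0\le l\le L).
\end{align*}
From now on, $C$ and the constants in $O(\epsilon n)$ depend only on $T$, $g$ and $N$. All statements hold for $a$ large, depending on $\epsilon$.

The expansion of $E^u(x)$ by $T^{a'}$, and that of $E^s(x)$ by $T^{-b'}$, are both $e^{a\chi_1+O(\epsilon n)}$. By Lemma~\ref{ball}, there is a radius $\eta=e^{-a\chi_1+O(\epsilon n)}$ such that every point of the open disc $D_x=B(x,\eta)$ stays within $\delta$ of the orbit of $x$ at all times in $[-b'-3L,a'+3L]$. Two different $x$ are at least $3\delta$ apart at one of these times, so the discs are disjoint. Let $\mathbf D$ be their union.

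Put $W(x)=\exp\sum_{k=-b'}^{a'-1}\phi(T^kx)$. Since $\eta^\alpha=e^{-ta\chi_1-vb\chi_2+O(\epsilon n)}$, \eqref{eq} gives, for each type,
\begin{equation}\label{mass}
\eta^\alpha\sum_{x\text{ of type }(i,j)}W(x)\ge Q^ne^{-C\epsilon n}.
\end{equation}
Finally, put $V_j^\pm=\{y\mid d(T^{\pm l}y,T^{\pm l}p^\pm_j)\le3\delta\text{ for }0\le l\le L\}$ and $V^\pm=\bigcup_jV^\pm_j$.

\begin{lemma}[Non-recurrence]\label{nr}
Let $y\in\mathbf D$. Then $T^ky\notin V^+$ for $a'-n'<k<a'$, and $T^ky\notin V^-$ for $-b'<k<-b'+n'$. Moreover, $T^k\mathbf D\cap\mathbf D=\emptyset$ for $0<k<n'$.
\end{lemma}

\begin{proof}
Let $y\in D_x$, with $x$ of type $(i,j)$. Suppose that $T^ky\in V^+_{j'}$ with $a'-n'<k<a'$. Then, during $[k,k+L]$, the orbit of $x$ follows that of $p^+_{j'}$ within $4\delta$. It also follows that of $p_j^+$ within $\delta$ for $L$ steps, starting at each of the times $a'-n'$ and $a'$. By \eqref{sep}, these intervals cannot overlap, so $[k,k+L]\subset(a'-n'+L,a')$.

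In this last interval, outside a bounded number of times, $x$ shadows the segments of $p_i^-$, $z_2$ and $z_1$. These three segments must therefore visit $O_+$ at least $L-O(1)$ times. But the first visits it a bounded number of times, and the other two at most $3L/10$ times in total. This is a contradiction. The claim for $V^-$ is symmetric.

If $y$ and $y'=T^ky$ both lie in $\mathbf D$, with $0<k<n'$, then $T^{a'-k}y'=T^{a'}y\in V^+$. This contradicts the first claim.
\end{proof}

\subsection{Proof of Theorem~\ref{generic}}
We know that $\rho_*\le Q_\alpha$, by Theorem~\ref{main}, and that $d_g$ converges for $|z|<1/Q_\alpha$, by \cite{Ki}.

\smallskip
{\bf A Baire reduction.} Given $n$ and smooth real functions $\varphi_0,\dots,\varphi_N$ and $\psi_0,\dots,\psi_N$, let $\mathbf A$ be the matrix with entries $\int\psi_j\,\LL_g^n\varphi_i$. For integers $N,K$ and rational $\rho>0$, let $Z_{N,K,\rho}$ be the set of those $g$ (in case (b), of those $T$) for which the least singular value of $\mathbf A$ is at most $K\rho^n$, for all $n$ and all such functions of $C^N$ norm at most $1$. This set is closed.

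Suppose that $\ress<\rho$ on some space $\BB$ for $\LL_g$. By continuity of the inclusions, $\|\varphi\|_\BB\le K_0\|\varphi\|_{C^N}$ and $|\langle u,\psi\rangle|\le K_0\|u\|_\BB\|\psi\|_{C^N}$ for large $N$. Also, $\LL_g^n$ is the sum of an operator of bounded rank and an operator of norm $O(\rho^n)$. So we are in $Z_{N,K,\rho}$ for some $N$ and $K$.

Similarly, write $d_g(z)=\sum_n\mathsf d_n(g)z^n$. If the radius of convergence exceeds $1/\rho$, then $g$ lies in one of the closed sets $Z'_{K,\rho}=\{g\mid\forall n,\ |\mathsf d_n(g)|\le K\rho^n\}$.

The boundary of a closed set is nowhere dense. So it suffices to show that a point with $Q_\alpha>\rho$ is not interior to $Z_{N,K,\rho}$ or to $Z'_{K,\rho}$. We apply the construction above at such a point. Let $\beta_x\ge0$ be a standard bump function, compactly supported in $D_x$, with $\beta_x(x)=1$. We shall choose coefficients $|c_x|\le e^{-\epsilon n}$. The function
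$$f=\sum_xc_x\eta^\alpha\beta_x$$
has $C^\alpha$ norm at most $Ce^{-\epsilon n}$, so $\tilde g=g(1+f)\to g$ as $a\to\infty$. If $g>0$, the $c_x$ below will be real.

\smallskip
{\bf Correlations, case (a).} Choose smooth $\varphi_i,\psi_j:M\to[0,1]$, supported in $V^-_i$ and $V_j^+$, and equal to $1$ on the analogous sets with $2\delta$ in place of $3\delta$. The relevant distances are at least $\delta e^{-CL}$, so their $C^N$ norms can be taken at most $e^{C\epsilon n}$. We have
$$\mathbf A_{ij}(g)=\int\varphi_i(T^{-b'}z)\psi_j(T^{a'}z)w(z)\,dz,\qquad w(z)=|\det DT_z^{a'}|\prod_{k=-b'}^{a'-1}g(T^kz).$$
Suppose that the integrand is nonzero at $z$, and that $T^kz\in\mathbf D$ for some $k\in[-b',a')$. Lemma~\ref{nr}, applied to $T^kz$, shows that $k=0$. Moreover, on $D_x$ the product $\varphi_i\circ T^{-b'}\cdot\psi_j\circ T^{a'}$ is $1$ if $x$ has type $(i,j)$, and $0$ otherwise. So we have the exact identity
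$$\mathbf A_{ij}(\tilde g)-\mathbf A_{ij}(g)=\sum_{x\text{ of type }(i,j)}c_x\eta^\alpha\int\beta_xw.$$
By bounded distortion, $w/w(x)$ is close to $1$ on $D_x$, and $\eta^2|w(x)|=W(x)e^{O(\epsilon n)}$. By \eqref{mass}, we can give these $(N+1)^2$ differences any values of modulus at most $\Lambda=Q^ne^{-C\epsilon n}$, independently of each other (real values if $g>0$).

Write $\mathbf A(g)=U|\mathbf A(g)|$ with $U$ unitary, and orthogonal if $g>0$. Choose the matrix of differences to be $\Lambda U$. Then $\mathbf A(\tilde g)=U(|\mathbf A(g)|+\Lambda)$ has least singular value at least $\Lambda$. Normalising the $\varphi_i$ and $\psi_j$ in $C^N$ costs a further factor $e^{-C\epsilon n}$. If $\epsilon$ was chosen with $Qe^{-C\epsilon}>\rho$, then $\tilde g\notin Z_{N,K,\rho}$ for large $a$.

\smallskip
{\bf The determinant.} By Lemma~\ref{nr}, $\mathbf D$ contains no periodic point of period less than $n'$, and an orbit of period $n'$ meets $\mathbf D$ at most once. By expansivity, $x$ is the only fixed point of $T^{n'}$ in $D_x$. So the sums over periodic points defining $d_g$ are unchanged below order $n'$, and
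$$\mathsf d_{n'}(\tilde g)-\mathsf d_{n'}(g)=-\sum_xc_x\eta^\alpha\frac{\prod_{k=0}^{n'-1}g(T^kx)}{|\det(\mathrm{id}-DT_x^{-n'})|}.$$
The fraction has modulus $W(x)e^{O(\epsilon n)}$, and $n'=n+O(\epsilon n)$. By \eqref{mass}, we can make $|\mathsf d_{n'}(\tilde g)|\ge Q^{n'}e^{-C\epsilon n'}$. So $\tilde g\notin Z'_{K,\rho}$ if $\epsilon$ is small and $a$ is large. This proves (a).

\smallskip
{\bf Correlations, case (b).} The surface $M$ is a torus, and now $\mathbf A_{ij}(T)=\int\varphi_i\cdot\psi_j\circ T^n$. Multiply each $\psi_j$ by a smooth real function $u_j$, independent of $a$, whose differential does not vanish on the unstable cones near $p_j^+$. Let $e_x\in E^u(Tx)$ be a unit vector. For real $|c_x|\le e^{-\epsilon n}$, put
$$\tilde T=T+\sum_xc_x\eta^r\beta_xe_x.$$
Then $\tilde T\to T$ in $C^r$ as $a\to\infty$, and $\tilde T(D_x)=T(D_x)$. So an orbit of length $n$, for either map, meets $\mathbf D$ at most once. By Lemma~\ref{nr}, it contributes to $\mathbf A$ only if this visit, when it exists, takes place at time $b'$. Therefore
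$$\mathbf A_{ij}(\tilde T)-\mathbf A_{ij}(T)=\sum_{x\text{ of type }(i,j)}\int_{D_x}w(z)\bigl(u_j(T^{a'-1}\tilde Tz)-u_j(T^{a'}z)\bigr)\,dz,$$
where $w>0$ is defined as above, with $g=|\det DT|^{-1}$.

The segment from $Tz$ to $\tilde Tz$ lies in $T(D_x)$, as one sees by scaling $c_x$. On $T(D_x)$ the vector $e_x$ lies in the unstable cone. So the derivative of $u_j\circ T^{a'-1}$ along $e_x$ has constant sign there, and modulus at least $\eta^{-1}e^{-C\epsilon n}$. Hence the term of $x$ is a continuous function of $c_x$, it changes sign with $c_x$, and its modulus is at least $|c_x|\eta^\alpha W(x)e^{-C\epsilon n}$. By \eqref{mass} and the intermediate value theorem, the differences can again be given any real values of modulus at most $Q^ne^{-C\epsilon n}$. We conclude as in case (a).\qed

\appendix

\section{A space with smaller essential spectral radius in dimension three}\label{three}

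Let $T$ be the automorphism of $\mathbb T^3$ given by an integer matrix with characteristic polynomial $X^3-3X+1$, and let $g=1$. The polynomial is irreducible, and its roots are real, with moduli $\lambda_1<1<\lambda_2<\lambda_3$ and $\lambda_1\lambda_2\lambda_3=1$. Take $v>0$ and $t=2v$. Then
$$Q^{t,v}=\max\{\lambda_2^{-2v},\lambda_1^v\}=\lambda_2^{-2v}>\lambda_1^v.$$

The operator $\LL_g$ sends the Fourier mode $k$ to the mode $Bk$, where $B=(T^{-1})^{tr}$. Let $l_1,l_2,l_3$ be conjugate linear forms, with algebraic integer coefficients, such that $|l_i(Bk)|=\lambda_i^{-1}|l_i(k)|$. For $k\in\mathbb Z^3\setminus\{0\}$, the product $l_1(k)l_2(k)l_3(k)$ is a nonzero integer. So $C^{-1}|k|^{-2}\le|l_1(k)|\le C|k|$. Let $\BB$ be the Hilbert space with norm
$$\|\varphi\|^2=|\hat\varphi(0)|^2+\sum_{k\ne0}|l_1(k)|^{-2v}|\hat\varphi(k)|^2.$$
It lies between the Sobolev spaces $H^{t}$ and $H^{-v}$, so it satisfies \eqref{reg}. On distributions of mean zero, $\LL_g$ is $\lambda_1^v$ times a unitary operator. Hence $\ress=\lambda_1^v<Q^{t,v}$.

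The lower bound of Theorem~\ref{univ} is here $\max\{\lambda_3^{-2v},\lambda_1^v\}=\lambda_1^v$. So it is attained, and it cannot be replaced by $Q^{t,v}$ in dimension three.

\section{Non-stationary phase in finite smoothness}\label{nsp}

The following lemma replaces the integrations by parts of \cite{BT1,Ba1}. Only one frequency scale appears in it.

\begin{lemma}\label{NS}
Let $a\in C_c^\infty(\R^k)$, and let $\Sigma\subset\R^n$ be compact. Let $f:\R^k\to\mathbb C$ and $H:\R^k\to\R^n$ be such that $f$ and $DH$ have finite $C^\alpha$ norm. Assume that $DH_x^{tr}(\Sigma)\cap\supp a=\emptyset$ for all $x\in\supp f$. If $0<\hbar\le1$, and $w$ is a Schwartz function whose Fourier transform is supported in $\hbar^{-1}\Sigma$, then for all $x$
$$|a(\hbar D)(f\cdot w\circ H)(x)|\le C\hbar^\alpha\int_{\R^n}\langle z\rangle^{-n-1}|w(H(x)+\hbar z)|\,dz.$$
The constant depends only on $a$, $\Sigma$, $\alpha$ and the norms of $f$ and $DH$.
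\end{lemma}

\begin{proof}
Fix $x$. Put $W(z)=w(H(x)+\hbar z)$, and let $I$ be the integral on the right. The Fourier transform of $W$ is supported in $\Sigma$, so $W$ is its own convolution with a fixed Schwartz function. Hence $|\partial^\beta W(z)|\le C_\beta\langle z\rangle^{n+1}I$.

Let $\mathsf k$ be the Schwartz function with $\int\mathsf k(e)\exp(i\eta\cdot e)\,de=a(\eta)$. The quantity to be estimated is $\int\mathsf k(e)E_e(\hbar)\,de$, where
$$E_e(\tau)=f(x+\tau e)\,W\Bigl(\int_0^1DH_{x+\theta\tau e}\,e\;d\theta\Bigr).$$
The $C^\alpha[0,1]$ norm of $E_e$ is at most $C\langle e\rangle^{N}I$, for some $N=N(\alpha,n)$. So $E_e(\hbar)$ differs from its Taylor polynomial at $0$, of degree $\lceil\alpha\rceil-1$, by at most $C\hbar^\alpha\langle e\rangle^NI$.

If $x\notin\supp f$, this polynomial is zero. Otherwise, each of its coefficients is a finite sum of terms $P(e)(\partial^\beta W)(DH_xe)$, with $P$ a polynomial. By Fourier inversion, the integral of such a term against $\mathsf k$ involves only derivatives of $a$ at points of $DH_x^{tr}(\Sigma)$. It therefore vanishes, and only the remainder contributes.
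\end{proof}

\begin{thebibliography}{99}
\bibitem{Ba1} V. Baladi, \emph{The quest for the ultimate anisotropic Banach space}, J. Stat. Phys. 166 (2017), 525--557; correction, ibid. 170 (2018), 1242--1247.
\bibitem{Ba2} V. Baladi, \emph{Characteristic functions as bounded multipliers on anisotropic spaces}, Proc. Amer. Math. Soc. 146 (2018), 4405--4420.
\bibitem{BT1} V. Baladi and M. Tsujii, \emph{Anisotropic H\"older and Sobolev spaces for hyperbolic diffeomorphisms}, Ann. Inst. Fourier 57 (2007), 127--154.
\bibitem{BT2} V. Baladi and M. Tsujii, \emph{Dynamical determinants and spectrum for hyperbolic diffeomorphisms}, Contemp. Math. 469 (2008), 29--68.
\bibitem{BKL} M. Blank, G. Keller and C. Liverani, \emph{Ruelle--Perron--Frobenius spectrum for Anosov maps}, Nonlinearity 15 (2002), 1905--1973.
\bibitem{Bo} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.
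\bibitem{BCC} O. Butterley, G. Canestrari and R. Castorrini, \emph{Discontinuities cause essential spectrum on surfaces}, arXiv:2306.00484.
\bibitem{BCJ} O. Butterley, G. Canestrari and S. Jain, \emph{Discontinuities cause essential spectrum}, Comm. Math. Phys. 398 (2023), 627--653.
\bibitem{BS} O. Butterley and D. Smania, \emph{Discontinuous observables as an obstruction for small essential spectral radius}, arXiv:2506.07613.
\bibitem{CFH} Y.-L. Cao, D.-J. Feng and W. Huang, \emph{The thermodynamic formalism for sub-additive potentials}, Discrete Contin. Dyn. Syst. 20 (2008), 639--657.
\bibitem{CI} P. Collet and S. Isola, \emph{On the essential spectrum of the transfer operator for expanding Markov maps}, Comm. Math. Phys. 139 (1991), 551--557.
\bibitem{GL} S. Gou\"ezel and C. Liverani, \emph{Banach spaces adapted to Anosov systems}, Ergodic Theory Dynam. Systems 26 (2006), 189--217.
\bibitem{GuL} V. M. Gundlach and Y. Latushkin, \emph{A sharp formula for the essential spectral radius of the Ruelle transfer operator on smooth and H\"older spaces}, Ergodic Theory Dynam. Systems 23 (2003), 175--191.
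\bibitem{He} H. Hennion, \emph{Sur un th\'eor\`eme spectral et son application aux noyaux lipschitziens}, Proc. Amer. Math. Soc. 118 (1993), 627--634.
\bibitem{Je} M. J\'ez\'equel, \emph{Local and global trace formulae for smooth hyperbolic diffeomorphisms}, arXiv:1712.06322.
\bibitem{Ka} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980), 137--173.
\bibitem{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge Univ. Press, 1995.
\bibitem{Ki} A. Yu. Kitaev, \emph{Fredholm determinants for hyperbolic diffeomorphisms of finite smoothness}, Nonlinearity 12 (1999), 141--179.
\bibitem{Nu} R. D. Nussbaum, \emph{The radius of the essential spectrum}, Duke Math. J. 37 (1970), 473--478.
\end{thebibliography}
\end{document}
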